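\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\eps}{\varepsilon}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\dR}{\,\frac{dR}{R}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fd}{\mathfrak{d}}
\DeclareMathOperator{\spt}{spt}

\begin{document}
\title[Generic free boundary flow in arbitrary domains]{Generic singularities of free boundary flow in arbitrary domains}
\author{Claude}
\date{Autonomous unpublished manuscript}

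\begin{abstract}
We classify the singularities of generic mean curvature flow with free boundary in every smooth bounded domain of dimension three, four or five. No convexity, entropy, topological or multiplicity assumption is made. For almost every level set of the flow, each singularity is a multiplicity-one cylinder, a multiplicity-one half-cylinder, or a collision of a single sheet with the wall of the domain. Collisions are generically absent if and only if the domain is mean-convex. The main step is a generic multiplicity-one theorem which uses no genus bound and remains valid in the presence of collisions.
\end{abstract}
\maketitle

\section{Introduction}

Mean curvature flow deforms a hypersurface in the direction of its mean curvature vector. In the free boundary problem the hypersurface is confined to a container $\bar\Omega\subset\RR^{n+1}$ and meets the wall $\partial\Omega$ at a right angle. The flow can be continued past singularities as a level set flow \cite{GigaSato,Sato} or as a Brakke flow \cite{MizunoTonegawa,Edelen}. Bao and Haslhofer proved that the continuation is unique as long as the singularities are cylindrical or half-cylindrical, first in convex domains \cite{BH1} and then in general domains \cite{BH2}. See \cite{Ghosh} for uniqueness of tangent flows and \cite{EHIZ} for mean-convex flows. This leaves the question of which singularities actually occur. Accordingly, the multiplicity-one conjecture and the genericity conjecture for free boundary flows are named in \cite{BH1} as the next problems.\\

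For closed surfaces in $\RR^3$, multiplicity one was proved by Bamler-Kleiner \cite{BK}, and Sun-Wang-Xue \cite{SWX} found another proof at the first singular time. Huisken's genericity conjecture in $\RR^3$ then follows from work of Chodosh-Choi-Mantoulidis-Schulze \cite{CCMS1,CCS}, which builds on Colding-Minicozzi \cite{CM}. In $\RR^4$ and $\RR^5$, Chodosh-Mantoulidis-Schulze \cite{CMS} proved genericity for entropy at most $2$, and in general under a strong multiplicity-one hypothesis.

Both proofs of multiplicity one use control of the genus. In a general container this control is lost already for surfaces. An interior point of the surface can run into the wall, and the weak flow then tears open, or ``pops'' \cite{Edelen}. Such a collision can create topology, and after reflection its tangent flow is a plane of multiplicity two. Moreover, collisions persist under perturbation. Hence, in general domains, even the statements of the two conjectures have to be amended.\\

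In this paper we show that for generic flows collisions are the only amendment needed.

\subsection*{Main results}
Let $\Omega\subset\RR^{n+1}$, $n\ge2$, be any smooth bounded domain, and let $u_0\in C^\infty(\bar\Omega)$ have vanishing normal derivative on $\partial\Omega$. Every smooth free boundary hypersurface bounding a region of $\bar\Omega$ is a regular level set of such a function. Let $u$ be the viscosity solution of
\begin{equation}
u_t=|Du|\operatorname{div}\frac{Du}{|Du|},\qquad Du\cdot\nu_{\partial\Omega}=0,\qquad u(\cdot,0)=u_0 .
\end{equation}
For almost every $s$, the spacetime set $\MM^s=\{u=s\}$ is the support of a unit density free boundary Brakke flow, which we denote by the same symbol (see Lemma \ref{lem:generic}). Tangent flows are always considered for negative times only.

As in \cite{BH1}, a singular point is \emph{cylindrical} if its tangent flows are round shrinking cylinders $\RR^k\times S^{n-k}$, $0\le k<n$, of multiplicity one. It is \emph{half-cylindrical} if it lies on the wall and its tangent flows are of the form $\RR^k_+\times S^{n-k}$ or $\RR^k\times S^{n-k}_+$, again of multiplicity one. We add a third type.

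\begin{definition}[collisions]
A point $(x_0,t_0)\in\MM^s$ with $x_0\in\partial\Omega$ is a collision if every tangent flow at $(x_0,t_0)$ is the static hyperplane $T_{x_0}\partial\Omega$ with multiplicity one, counted before reflection.
\end{definition}

Our main theorem says that this list is complete.

\begin{theorem}[generic singularities]\label{thm:main}
Let $n+1\le5$. For almost every $s$, every singular point of $\MM^s$ is cylindrical, half-cylindrical, or a collision.
\end{theorem}

The theorem holds for all time, including after any number of collisions. We can also say exactly when the third type is needed.

\begin{corollary}[role of mean-convexity]\label{cor:convex}
Let $n+1\le5$. If $\Omega$ is mean-convex, then for almost every $s$ all singular points of $\MM^s$ are cylindrical or half-cylindrical. If $\Omega$ is not mean-convex, then collisions occur for a nonempty open set of initial hypersurfaces.
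\end{corollary}

Thus, in these dimensions, the hypothesis of the well-posedness theorem of \cite{BH1} holds generically. Taking for $\Omega$ a large ball also removes the entropy bound from the results of \cite{CMS} in $\RR^4$ and $\RR^5$.

The bulk of the paper is devoted to the following result. By a \emph{smooth model} we mean a smooth, connected, properly embedded self-shrinker of multiplicity one, either without boundary or with classical free boundary in a half-space.

\begin{theorem}[generic multiplicity one]\label{thm:mult}
Let $n+1\le6$. For almost every $s$ and every $X_0\in\MM^s\cap\{t>0\}$, one of the following holds.
\begin{enumerate}[(i)]
\item $X_0$ is a collision.
\item For every $\eps>0$ there is a set $\TT\subset\mathbb N$ of lower density at least $1-\eps$, such that all tangent flows at $X_0$ along the scales $e^{-\tau}$, $\tau\in\TT$, are smooth models.
\end{enumerate}
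If $\Omega$ is mean-convex, then (ii) holds.
\end{theorem}

We do not prove multiplicity one for all initial data, and we do not claim that generic collisions are transversal. The restriction $n+1\le5$ in Theorem \ref{thm:main} comes from the same dimension count as in \cite{CMS}.

\subsection*{Outline of the proofs}
We work with the smooth graphical approximations of Evans-Spruck \cite{ES4}. They carry a positive Jacobi field $\varphi$, which for almost every level can grow only polynomially near any point. This bound replaces the genus bound.

Following an idea of Bamler-Kleiner \cite{BK}, we use that the logarithm of the distance between two sheets is a supersolution of the heat equation. So sheets can approach each other only with the help of necks. In Section \ref{sec:necks} we show that the growth of $\log\varphi$ caused by necks exceeds the loss of separation by an arbitrarily large factor.

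The wall causes a further difficulty. Its curvature can make the distance from a sheet to the wall collapse at no cost, and the resulting thin film may be perforated at arbitrarily small scales. A single separation function would mistake this for a collapse of two sheets. We therefore count, at each point, the \emph{scales} at which the flow is neither a single graph nor a single, possibly perforated, film. This count is insensitive to the curvature of the wall, and in Section \ref{sec:mult} it yields multiplicity one. A second count, which does see films, shows that a point cannot alternate between wall-like and other behaviour. In Section \ref{sec:generic} we conclude by comparing the growth of $\varphi$ with the dimension of the bad set, in the spirit of \cite{CCMSlow,CMS}.

\section{Sheets and necks for free boundary flows}

We write $P(X,R)=B(x,R)\times(t-R^2,t+R^2)$, and $h$ for the distance to the wall. The symbols $\nabla,\Delta$ are intrinsic, $D$ is ambient, and $\iint$ means integration against $d\mu_t\,dt$. Free boundary varifolds in a half-space are doubled when convenient.

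From Edelen \cite{Edelen} we use the compactness theorems, the monotone reflected Gaussian density ratio $\Theta(X,R)$, and the local regularity theorem. By the latter and \cite{WhiteReg}, smooth flows converge smoothly wherever their limit is smooth, has multiplicity one, and meets the wall only orthogonally. We also use the following three facts for $m$-dimensional integral varifolds in $\RR^{m+1}$ that are stationary for area or for Gaussian area.
\begin{itemize}
\item[(MP)] If such a varifold touches a smooth connected stationary hypersurface from one side, then it contains it \cite{SW}.
\item[(Fr)] In the Gaussian case, any two such varifolds intersect \cite[Corollary C.4]{CCMS1}.
\item[(Reg)] Let $m\le6$. Suppose the varifold has no classical singularities, and that for some constant $\kappa$ all test functions on its regular part satisfy
\begin{equation}\label{eq:stab}
\int|A|^2f^2\le\int|\nabla f|^2+\kappa\int f^2
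\end{equation}
(with Gaussian weight in the second case). Then it is smooth, with local curvature estimates depending on $\kappa$ and the area ratios. See \cite{SS} and \cite[Section 18]{Wic}, and for the lower order term also \cite[Section 12]{CM} and \cite{Zhu}. In particular, complete embedded stable minimal hypersurfaces with Euclidean area growth are flat.
\end{itemize}

\subsection{Smooth approximation}
It suffices to treat bounded time intervals and levels near a regular value of $u_0$. After a monotone relabeling we may assume that $u_0$ is locally constant outside a collar foliated by regular level sets. By \cite{Huisken89}, the Neumann problem
\begin{equation}
\partial_tu^\epsilon=\sqrt{\epsilon^2+|Du^\epsilon|^2}\,H^\epsilon,\qquad H^\epsilon=\operatorname{div}\frac{Du^\epsilon}{\sqrt{\epsilon^2+|Du^\epsilon|^2}},
\end{equation}
with initial value $u_0$ has a global classical solution. The graphs $N=\{z=(u^\epsilon-s)/\epsilon\}$ are smooth embedded free boundary flows in $\bar\Omega\times\RR$ of dimension
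\[
m=n+1\le6 .
\]
By monotonicity, their area ratios are bounded independently of $\epsilon$ and $s$. All constants may depend on this bound and on $\Omega$.

The function $\varphi=(\epsilon^2+|Du^\epsilon|^2)^{-1/2}$ satisfies $\heat\varphi=|A|^2\varphi$, and the normal derivative of $\log\varphi$ along $\partial N$ is bounded. Fix $p\in C^\infty(\bar\Omega)$ with $|p|\le10^{-3}$ and with large positive outward normal derivative. For $C$ large, the function
\[
\ell=\log\varphi+p+C(1+t)
\]
has bounded nonnegative outward derivative, and
\begin{equation}\label{eq:g}
g:=\heat\ell\ge|A|^2+\tfrac12|\nabla\ell|^2,\qquad \ell\ge0 .
\end{equation}
In particular $Du^\epsilon$ is uniformly bounded. So is $\partial_tu^\epsilon$, by the maximum principle, and $u^\epsilon\to u$ uniformly by the comparison principle of \cite{GigaSato}.

Part (a) of the next lemma goes back to \cite{ES4}. See \cite{Aimi,LU} for Neumann versions.

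\begin{lemma}[generic levels]\label{lem:generic}
There is a sequence $\epsilon_j\to0$ such that for almost every $s$ the corresponding flows $N^j$ satisfy:
\begin{enumerate}[(a)]
\item $N^j\to\MM^s\times\RR$, where $\MM^s$ is a free boundary Brakke flow with measure $\mathcal H^n\llcorner(\Omega\cap\{u(\cdot,t)=s\})$ for almost every $t$. Its support is $\{u=s\}$, and $u-s$ changes sign near each point of the support.
\item $\liminf_j\iint_{N^j\cap\{|z|\le1\}}\varphi<\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\varphi\,d\mu=dx/\epsilon$. Hence, for every spacetime set $U$ and interval $I$,
\begin{equation}\label{eq:coarea}
\int_\RR\iint_{N\cap\{(x,t)\in U,\,z\in I\}}\varphi\,ds=|U||I| .
\end{equation}
So (b) follows from Fatou's lemma.

The norm $\|H^\epsilon\|_{L^1(\Omega)}$ is initially bounded. It is nonincreasing, because $\partial_tH^\epsilon$ is a divergence form elliptic operator applied to $\partial_tu^\epsilon$, with zero boundary flux, and $\partial_tu^\epsilon$ has the sign of $H^\epsilon$. Thus
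\[
\int|Du^\epsilon|\le-\int u^\epsilon H^\epsilon+o(1)=-\int uH^\epsilon+o(1)\le\int|Du|+o(1).
\]
By the coarea formula and lower semicontinuity of perimeter, the area measures therefore converge as claimed for almost every $(s,t)$, along a fixed subsequence. Discard the countably many local extremal values of $u$. Then each point of $\{u=s\}$ is a limit of points of $\{u^{\epsilon_j}=s\}$, so it lies in the support by monotonicity.
\end{proof}

For $k\ge8$ and $c\in\RR$ put
\begin{equation}\label{eq:psi}
\psi=\tfrac12\Big(1-\tanh\frac{\ell-c}{k}\Big),\qquad \Psi=1\Big/\cosh\frac{\ell-c}k .
\end{equation}
By \eqref{eq:g}, $\heat\psi\le-\Psi^2g/4k$, and $\psi$ has nonpositive outward derivative. Integrating against a cutoff with Neumann boundary condition, we get on every magnification of $N$ that
\begin{equation}\label{eq:window}
\iint_{P(0,L)}\Psi^2g\le C_Lk,\qquad \iint_{P(0,L)}|\nabla\Psi|^2+|\nabla\psi|^2\le\frac{C_L}k .
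\end{equation}

\subsection{Sheets, films and necks}
Suppose that in some parabolic ball $N$ is the disjoint union of two relatively closed parts $N'$ and $N''$. For $x\in N'_t$ set
\begin{equation}\label{eq:d}
d(x,t)=\inf_{y\in N_t''}|x-y|\,e^{p(x)+p(y)} .
\end{equation}
We use $d$ only where it is small and the infimum is attained inside the ball. There it is locally semiconcave. Let $\alpha\in[0,1]$ be the cosine of the angle between the tangent planes at $x$ and at a minimizer $y$. The following is a free boundary form of the separation inequality of \cite{BK}; compare also \cite{Andrews,BH2}.

\begin{lemma}[separation]\label{lem:sep}
The outward derivative of $d$ is nonnegative, $|\nabla d|\le C$, and $\heat\log d\ge-C/d$. For every $c_1>0$, wherever $\alpha\ge c_1$ and $d$ is sufficiently small,
\[
\heat\log d\ge c|\nabla\log d|^2-C .
\]
\end{lemma}

\begin{proof}
If one of $x,y$ lies on the wall, the inward derivative of $\log|x-y|$ in that variable is at most $C(\Omega)$. By the choice of $p$, this gives the first claim and shows that $y\notin\partial N$. Hence $(x-y)/|x-y|=\pm\nu(y)+O(d)$.

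Choose orthonormal frames $e_i$ at $x$ and $e_i'$ at $y$ with $e_i=e_i'$ for $i\ge2$ and $e_1\cdot e_1'=\alpha$. Let $\mathcal L$ be the sum of the second derivatives in the directions $(e_i,e_i')$. Then $(\partial_t-\mathcal L)|x-y|^2=-4(1-\alpha)$, and so
\begin{align*}
|x-y|^2(\partial_t-\mathcal L)\log|x-y|
&=-2(1-\alpha)+2\Big(\frac{x-y}{|x-y|}\cdot(e_1-e_1')\Big)^2\\
&=(1-\alpha)(2\alpha+O(d)).
\end{align*}
The terms involving $p$ contribute $O(1)$. Finally, $|\nabla\log d|^2\le C(1-\alpha)/d^2+C$.
\end{proof}

We will fix small constants $c_1$, then $\eta$, then $R_0$.

\begin{definition}[sheets]
Let $X\in N$ and $R\le R_0$. The set $N\cap P(X,10R)\cap\{h\le\eta R\}$ is a \emph{film} if it contains $X$, its time slices have area at most $\frac32|B^m_{10R}|$, and $N\cap P(X,10R)$ avoids $\{\eta R<h<2\eta R\}$.

If it is not a film, consider the component of $N\cap P(X,10R)$ through $X$. This is a \emph{graphical sheet} if, after rescaling by $1/R$, it is a graph of $C^2$-norm at most $\eta$ over part of a hyperplane.

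A \emph{sheet} is a film or a graphical sheet. It is \emph{isolated} if it contains $N\cap P(X,R/10)$.
\end{definition}

Films of a varifold in a half-space are defined in the same way, with the extra requirement that $|H|\le\eta/R$. A film need not be smooth, but we have the following.

\begin{lemma}[films]\label{lem:film}
If $\eta$ is small, every film $V$ of scale $1$ of a free boundary integral varifold has the following properties.
\begin{enumerate}[(a)]
\item Every free boundary integral varifold $W\le V$ with $|H|\le\eta$ that meets $B_2$ agrees with $V$ in $B_3$.
\item Either $V$ is the wall with multiplicity one in $B_1$, or $V$ has a regular point of multiplicity one in $B_2$ off the wall.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\eta\to0$, both $V$ and $W$ converge to the wall with positive integer multiplicity, which must be one. Thus the mass of $V-W$ tends to zero, and (a) follows from monotonicity.

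For (b), by the constancy theorem we may assume that $V$ has a point in $B_1$ off the wall. Point selection gives $x\in B_2\cap\spt V$ with $h(x)>0$ and $h\le2h(x)$ on $\spt V\cap B(x,h(x)/4\eta)$. If (b) fails, Allard's theorem shows that the density at $x$ is at least $2$. Double $V$, rescale by $1/h(x)$, and let $\eta\to0$. The limit is stationary, lies in a slab, has area ratios at most $2$, and has a point of density at least $2$ at height one. So it is a cone about this point, and hence lies in the plane at height one. This contradicts its reflection symmetry.
\end{proof}

For each $R$ choose a net $\{X_i\}\subset N$ with parabolic spacing comparable to $R/10^4$, piecewise constant in $R$. Choose ambient functions $\zeta_i\ge0$ supported in $P(X_i,R/100)$, with Neumann boundary condition and the natural derivative bounds, such that $\sum\zeta_i=1$ on $N$.

Call $(i,R)$ \emph{active} if $X_i$ has an isolated sheet at scale $R$. In that case let $d_i$ be the function \eqref{eq:d} from this sheet to the rest of $N\cap P(X_i,10R)$, truncated at $4R$. Put $d_i^0=d_i$ for graphical sheets with boundary on the wall, and $d_i^0=\min\{d_i,h\}$ for all other sheets.

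Fix a smooth nondecreasing $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. Fix a bump function $\bar\chi$ supported in $[\frac12,3]$ with $\bar\chi=1$ on $[1,2]$. Summing over active indices, define
\begin{equation}
\lambda_R=1-\sum\zeta_i\chi\Big(\frac{d_i}R\Big),\quad
\lambda^0_R=1-\sum\zeta_i\chi\Big(\frac{d^0_i}R\Big),\quad
b_R=\sum_{\text{films}}\zeta_i\bar\chi\Big(\frac{d_i}R\Big).
\end{equation}
Thus $\lambda_R$ vanishes where the flow is a single sheet at scale $R$, whereas $\lambda^0_R$ does not accept films. Finally, let $\sigma=(|\nabla h|-c_1)_+^2$. This function detects the steep parts of a film.

\begin{definition}[necks]\label{def:clean}
An active index $(i,R)$ is \emph{clean} if there is a function $d$ as in \eqref{eq:d}, truncated at $40R$, such that the following holds near $\spt\zeta_i$, with the same alternatives for all $R'\in[R/8,8R]$.
\begin{enumerate}[(1)]
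\item $1-\lambda_{R'}=\chi(d/R')$.
\item Either $\lambda^0_{R'}=\lambda_{R'}$; or $1-\lambda^0_{R'}=\chi(\min\{d,h\}/R')$ and $|\nabla h|\le\frac12$ on $\{h\ge R/10\}$.
\item Either $\sigma b_{R'}=0$ and $\alpha\ge c_1$; or $b_{R'}=\bar\chi(d/R')$, $\lambda^0_{R'}=1$, and $\alpha\ge c_1$ on $\{\sigma\le c_1^2\}$.
\end{enumerate}
A \emph{neck} is an active index that is not clean. We let $n_R$ be the indicator function of the union of the sets $\spt\zeta_i$ over all necks of scale $R$, and put $e_R=|\nabla\lambda_R|^2+R^{-2}n_R$.
\end{definition}

By a \emph{blowup sequence} we mean a sequence of approximating flows, magnified by factors tending to infinity, such that either $\iint|H|^2\to0$ locally, or $\iint|H-x^\perp/2t|^2\to0$ locally in $\{t<0\}$. We pass to subsequences freely. The limit is static in the first case and self-similarly shrinking in the second. We denote its slice at time $-1$ by $V$. In the shrinking case the limiting wall, if there is one, passes through the origin.

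\begin{lemma}[flat sheets are clean]\label{lem:clean}
The constants $c_1,\eta$ can be chosen so that the following holds. Consider a static blowup sequence with an active index of scale $1$ at the origin. Suppose that $V=V'+V''$ with disjoint supports, where $V'$ is a multiplicity-one hyperplane or half-hyperplane through the origin, possibly the wall. Then the index is eventually clean.
\end{lemma}

\begin{proof}
The varifold $V''$ avoids $B_{1/10}$. By compactness and (MP), it therefore stays at distance at least $200c_1$ from $V'$ in $B_{200}$, for some $c_1>0$ depending only on the area ratios. Take $\eta\ll c_1$. In $P(0,150)$ the flows split into parts $N'$ and $N''$, converging to $V'$ and $V''$. Let $d$ be the corresponding distance. The direction to a nearest point has normal component at least $4c_1$ with respect to $V'$. Hence $\alpha\ge c_1$ wherever the sine of the angle between $N'$ and $V'$ is at most $2c_1$.

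Consider a net point of scale $R'\in[\frac18,8]$ whose cutoff meets the given one. It lies in $N'$, and its sheet is the part of $N'$ in the corresponding ball. Indeed, if $V'$ is the wall, this part is a film, and otherwise $N'$ converges smoothly. If the sheet is not isolated, then $d<R'/2$ on the support of its cutoff, because the limit is static. This gives (1).

In (2), the second alternative holds if $V'$ is parallel or equal to a limiting wall, and the first holds otherwise. In (3), the second alternative holds if $V'$ is the wall, and the first holds otherwise.
\end{proof}

In particular, a fixed smooth flow has no necks at sufficiently small scales. So all the integrals below are finite.

\section{Instability of necks}\label{sec:necks}

Consider a blowup sequence with limit $V$. A \emph{face} of $V$ is a connected component of the set of points near which $V$ is smooth with multiplicity one. By the maximum principle, a face either lies in the wall or meets it only orthogonally. In the latter case we call it \emph{free}. The convergence along free faces is smooth.

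\subsection{Regularity of faces}
In the shrinking case, the time intervals in the following statement refer to self-similar variables.

\begin{proposition}[regularity of faces]\label{prop:faces}
Let $\FF$ be a collection of faces with the following properties.
\begin{itemize}
\item[(H1)] If a film of $V$ with center $x$ and scale $R$ meets a face of $\FF$ in $B(x,R)$, then all faces meeting this film in $B(x,2R)$ belong to $\FF$.
\item[(H2)] Each free face in $\FF$ contains a ball along which the integral of $g$ over the times $(-T,T)$ has upper limit $O(1+T)$.
\item[(H3)] For $S\in\FF$ and bounded $B$, the integral $\int_{1/M}^1\iint e_R\dR$, taken over a unit time interval and along a compact subset of $S\cap B$, has upper limit $o(\log^2M)$ as $M\to\infty$, uniformly in the compact subset.
\end{itemize}
Then each $S\in\FF$ is closed, and hence is a component of $\spt V$. If $S$ is free, then it satisfies \eqref{eq:stab} for some $\kappa$, and suitable multiples of $\varphi$ converge on $S$, for all times, to a positive solution of the linearized equation.
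\end{proposition}

\begin{proof}
Let $Z=\bar S\setminus S$. We first treat free faces.

\emph{Step 1: The Jacobi field.} Integrate \eqref{eq:g} against a cutoff on the ball from (H2). This shows that the mean of $\ell$ on the ball changes by $O(1+T)$ in time $T$. By the Harnack inequality, for suitable constants $c_j$ the functions $e^{\ell-c_j}$ converge on $S$ to a positive solution of $\partial_t\varphi=\Delta\varphi+|A|^2\varphi$. It satisfies the Neumann condition and grows at most exponentially in time. Comparing with Dirichlet eigenfunctions gives \eqref{eq:stab} on $S$.

\emph{Step 2: The height function.} Let $v=\nu\cdot Dh$, which vanishes on $\partial N$. Let $\Psi$ be as in \eqref{eq:psi} with $c=c_j$, and let $\zeta$ be an ambient cutoff. For $w>0$, the divergence theorem gives
\[
\int\frac{(\zeta\Psi v)^2|\nabla h|^2}{(h+w)^2}=\int\frac{\nabla(\zeta\Psi v)^2\cdot\nabla h+(\zeta\Psi v)^2\Delta h}{h+w}.
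\]
We have $|\nabla v|\le|A|+o(1)$. Also $|\Delta h|\le C(h+|\nabla h|)$, up to an error tending to zero in $L^1$. By the Cauchy-Schwarz inequality and \eqref{eq:window},
\begin{equation}\label{eq:logh}
\limsup_j\iint\frac{(\zeta\Psi v)^2|\nabla h|^2}{(h+w)^2}\le Ck,
\end{equation}
uniformly in $w$. If there is no limiting wall, this step is not needed.

\emph{Step 3: $Z$ has zero capacity in $\bar S$.} Consider
\[
f_M=\frac1{\log M}\int_{1/M}^1(1-\lambda^0_R)\dR .
\]
If $\lambda^0_R(X)<1$, then $X$ lies on an isolated graphical sheet, and either this sheet has boundary or $h(X)\ge R$. This has two consequences. First, near $X$ we have $\lambda^0_{R'}=0$ for all $R'\le cR$. So at each point the scales with $\nabla\lambda^0_R\ne0$ have bounded logarithmic measure. Second, $f_M$ eventually vanishes within distance $c/M$ of $Z$. By Definition \ref{def:clean}(2),
\[
|\nabla f_M|^2\le\frac C{\log^2M}\Big(\int_{1/M}^1e_R\dR+\frac{v^2|\nabla h|^2}{(h+1/M)^2}\Big).
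\]
Now let $j\to\infty$, then $M\to\infty$, then $k\to\infty$, and use (H3), \eqref{eq:window} and \eqref{eq:logh}. At suitable times, the functions $\Psi f_M$ yield cutoffs on $S$ that vanish near $Z$, tend to $1$, and have locally vanishing Dirichlet energy.

\emph{Step 4: $Z$ is empty.} These cutoffs show that $\bar S$, with multiplicity one, is stationary and satisfies \eqref{eq:stab}. They also show that it has no classical singularities, since an edge has positive capacity. By (Reg), $\bar S$ is smooth. Then $\mathcal H^{m-1}(Z)=0$, as $Z$ has zero capacity.

The stationary varifold $V-\bar S$ meets $\bar S$ only in $Z$. Cutting off near $Z$, using the area ratio bound, we see that its parts on the two sides of $\bar S$ are separately stationary. By (MP) they are disjoint from $\bar S$. Hence $Z=\emptyset$.

\emph{Step 5: Faces in the wall.} Let $S$ lie in the wall. Suppose that a film meets $S$ in $B(x,R)$ but is not equal to the wall there. By Lemma \ref{lem:film}(b) and (H1), it meets a free face of $\FF$ in $B(x,2R)$. We have shown that this face is a component of $\spt V$, which contradicts Lemma \ref{lem:film}(a). So there is no such film.

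Now work in a bounded set, at scales $R$ so small that $|H|\le\eta/R$ there. For $x\in S$ let $\varrho(x)$ be the distance to $\spt V\setminus S$. Near $x$ we eventually have $\lambda_R=0$ if $R\le\varrho/20$. We eventually have $\lambda_R=1$ if $R\ge100\varrho$, because the limit of an isolated sheet at such a scale would contain both an open part of the wall and a point of $\spt V\setminus S$ near its center. This is impossible for a graphical sheet, and has just been excluded for a film.

Define $f_M$ as before, with $\lambda_R$ in place of $\lambda_R^0$. Near $S$ these are restrictions of ambient functions, uniformly Lipschitz for fixed $M$. By (H3) and lower semicontinuity, their limits show that $Z$ has zero capacity. Thus $\bar S$ is stationary, and so it is the whole wall. We conclude as in Step 4.
\end{proof}

\subsection{The cost of a neck}
For small $a>0$ put $\Phi=e^{-a\ell}\le1$. The \emph{weight} of a neck $(i,R)$ is the power of two $W$ with $W\le\sup_{\spt\zeta_i}\Phi<2W$. Set
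\[
\psi_W=\frac{\Phi^2}{\Phi^2+W^2},\qquad U_{R,L}=\{X:\Theta(X,LR)-\Theta(X,R/L)\ge1/L\}.
\]
Note that $\psi_W$ has the form \eqref{eq:psi} with $k=1/a$. We only consider times bounded away from zero.

\begin{theorem}[cost of a neck]\label{thm:neck}
For every $K$ there is a $\delta>0$ with the following property. Let $a,R\le\delta$, let $(i,R)$ be a neck of weight $W$, and rescale so that $X_i=0$ and $R=1$. Then one of the following holds, for some integers with $L,T,M,|k|\le1/\delta$, where $\log_2M$ is a power of two:
\begin{align}
\iint_{P(0,1/\delta)}|H|^2&\ge\delta,\tag{A}\\
\iint_{(B_L\times(-T,T))\cap U_{1,L}}g\,\psi_W&\ge K2^LT,\tag{B}\\
2^k\iint_{P(0,L)\cap\{g\ge2^k\}}\psi_W&\ge K(1+k^2)\,\#_L,\tag{C}\\
\int_{1/M}^1\iint_{P(0,L)}e_R\,\psi_W\dR&\ge K2^L(\log M)^{3/2}.\tag{D}
\end{align}
Here $\#_L$ is the number of necks of scale $1$ centered in $P(0,5L)$.
\end{theorem}

\begin{proof}
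Take counterexamples with $\delta\to0$, and write $\psi=\psi_W$. As (A) fails, they form a static blowup sequence. If $V$ is a hyperplane or half-hyperplane, then the isolated sheet forces multiplicity one, contradicting Lemma \ref{lem:clean}. Otherwise the spine of $V$, namely the set where the density equals the density at infinity, is a null set. Each compact subset of $\spt V$ disjoint from the spine is eventually in $U_{1,L}$, for some $L$ that is independent of the time interval. As (B) fails, along such a set we have
\begin{equation}\label{eq:notB}
\limsup_j\iint_{|t|<T}g\psi\le CT .
\end{equation}

By \eqref{eq:window}, $\iint|\nabla\psi|^2\le Ca\to0$. By the coarea formula, almost every superlevel set of $\psi$ at almost every time subconverges to a stationary integral free boundary varifold contained in $V$. On a face, such a varifold is all or nothing, by the constancy theorem. The same holds on a film, by Lemma \ref{lem:film}(a). So on faces and films $\psi$ is asymptotically constant in space. Moreover $|\heat\psi|\le Cag\psi$, so by \eqref{eq:notB} it is also asymptotically constant in time. Thus on each face and film $\psi$ converges in measure to a constant.

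The function $\psi$ is a bounded subsolution, and $\psi\ge\frac12$ at a point of $\spt\zeta_i$. By the mean value inequality, the constant $c_0$ belonging to the limit of the given sheet is positive. Let $\FF$ be the collection of faces with constant $c_0$. By Lemma \ref{lem:film}(b), it contains a face $S$ meeting the limit of the given sheet. Condition (H1) has just been shown. On free faces the Harnack inequality gives $\psi\ge c_0/2$ pointwise, so (H2) follows from \eqref{eq:notB}. Condition (H3) holds because (D) fails and $e_R\le CM^2$.

By Proposition \ref{prop:faces} and Lemma \ref{lem:film}(a), $S$ is a smooth component of $\spt V$ through the origin. By Lemma \ref{lem:clean} it is not flat. By (Reg), its double is unstable and has bounded curvature. We will show that (C) holds.

The limiting Jacobi field is a positive ancient solution on a manifold of bounded geometry. The Harnack inequality and Choquet's theorem therefore give the representation \cite{KT,Pinchover}
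\[
\varphi(x,t)=\int e^{\kappa t}v(x)\,d\varpi(\kappa,v)\qquad(t\le0).
\]
Here $\varpi$ is a finite measure on pairs with $v>0$, $v(0)=1$ and $(\Delta+|A|^2)v=\kappa v$. By instability, $\kappa\ge\kappa_0>0$ for all these pairs. Also $|\nabla\log v|\le C(1+\sqrt\kappa)$. Hence, on the intrinsic ball of radius $L$ and for $-L^2\le t\le-L^2/2$, large values of $\kappa$ contribute negligibly, and
\[
\kappa_0\le\partial_t\log\varphi\le C,\qquad|\nabla\log\varphi|\le C,
\]
with $C$ independent of $L$. So the limit $|A|^2+|\nabla\log\varphi|^2$ of $g$ is bounded there. Intrinsic balls in $S$ have volume comparable to $L^m$. Integrating $g=\heat\log\varphi$ against a cutoff gives $\iint g\ge cL^{m+2}$ for large $L$. Therefore, for some fixed $k$, the left side of (C) is eventually at least $cL^{m+2}$.

It remains to show that $\limsup_j\#_L=o(L^{m+2})$ along some sequence $L\to\infty$. There are $\eta'>0$ and $L'<\infty$ such that eventually no neck of scale $1$ is centered near a point $x$ at which $V$ has tilt excess at most $\eta'$ in $B(x,L')$. Indeed, otherwise a diagonal sequence of necks would converge to a union of parallel planes, contradicting Lemma \ref{lem:clean}. The blowdowns of $V$ subconverge, as varifolds, to a rectifiable cone. So the points of $B_{6L}$ violating this tilt bound have measure $o(L^m)$. This proves the claim, and (C) follows.
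\end{proof}

\section{Generic multiplicity one}\label{sec:mult}

Fix a level $s$ as in Lemma \ref{lem:generic}, and a point $X_0=(x_0,t_0)\in\MM^s$ with $t_0>0$. We identify $x_0$ with $(x_0,0)\in\bar\Omega\times\RR$. In this section $j$ runs through a subsequence along which the integrals in Lemma \ref{lem:generic}(b) are bounded. Write
\[
r=\sqrt{t_0-t}=e^{-\tau}.
\]

Using Fermi coordinates if $x_0\in\partial\Omega$, choose a smooth function $q$ comparable to $|x-x_0|^2$, with Neumann boundary condition, which agrees with $|x-x_0|^2$ to second order at $x_0$ and depends on $z$ only through the summand $z^2$. Let $\rho=(4\pi r^2)^{-m/2}e^{-q/4r^2}$. For bounded $F\ge0$ with nonpositive outward derivative, the computation of \cite{Huisken90} and the area ratio bound give
\begin{equation}\label{eq:mono}
\frac d{dt}\int F\rho\le\int\rho\,\heat F-\int|H-D^\perp\log\rho|^2F\rho+\frac Cr\sup F .
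\end{equation}
Taking $F=1$, we see that the dissipation
\[
\mathcal D(\tau_1)=\sup_{\tau_2}\limsup_j\iint_{\tau_1\le\tau\le\tau_2}|H-D^\perp\log\rho|^2\rho
\]
tends to zero as $\tau_1\to\infty$. By Lemma \ref{lem:generic}(b) and Chebyshev's inequality,
\begin{equation}\label{eq:poly}
\ell\le C\tau_2\quad\text{on }\{\tau\le\tau_2\},
\end{equation}
outside a set whose $\rho\,d\mu\,d\tau$-measure tends to zero as $\tau_1,\tau_2\to\infty$.

\subsection{Counting scales}
Given a large $J$, put $a=1/J$. Let $\vartheta(\tau)$ be the fourth power of a standard cutoff, supported in $[\tau_1,2J+1]$ and equal to $1$ on $[\tau_1+1,2J]$. Write $\av f=\iint f\,\Phi\rho\vartheta$. Since $\heat\Phi\le-ag\Phi$, formula \eqref{eq:mono} gives
\begin{equation}\label{eq:G}
\av g\le CJ .
\end{equation}
For small $\theta>0$, our count of scales is
\[
Q=\int_0^{R_0}\lambda_R\,\omega\dR\le J,\qquad\text{where }\ \omega=R^a\frac{\theta r}{\theta r+R}.
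\]
For small $\theta_1>0$, let $R_*=\theta_1\vartheta^{1/8}r^2/(r+|x-x_0|)$. Below this scale the weights $\rho$, $\vartheta$ and $\omega$ are essentially constant in spacetime. Define
\begin{gather*}
\fn=\int\frac{n_R+1_{R\ge R_*}}{R^2}\,\omega\dR,\qquad
\fs=\int\frac{\sigma b_R}{R^2}\,\omega\dR,\\
\fe=\int|\nabla\lambda_R|^2\omega\dR,\qquad
\fd=\frac1{r^2}\int_{\theta r/2}^{\theta r}\lambda_R\dR .
\end{gather*}
Let $\fe'$ be the part of $\fe$ coming from scales with $\sigma b_R\le c_1^2$. Then
\begin{equation}\label{eq:e}
\fe\le\fe'+C\fs .
\end{equation}

\begin{lemma}[counting necks]\label{lem:count}
For every $K$, if $\theta_1$ is small and $J,\tau_1,j$ are large, then
\[
\av\fn\le\frac CK\av{g+\fe+\fn}+C_KJ\big(\mathcal D(\tau_1)+\theta\big).
\]
\end{lemma}

\begin{proof}
Let $\delta$ be as in Theorem \ref{thm:neck}, and choose $\theta_1$ small in terms of $\delta$. The scales $R\ge R_*$ contribute at most $C\av{\theta rR_*^{-3}}\le C\theta\theta_1^{-3}J$.

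A neck of weight $W$ at a smaller scale contributes at most $CWR^m(\rho\vartheta\omega)(X_i)$, to be integrated against $dR/R$. We sum the four alternatives separately, first for fixed $R$ and $W$. The sum over $W$ is then controlled by $\sum_WW\psi_W\le C\Phi$.

(A) Since $R|D\log\rho|\le C\theta_1$, we may replace $H$ by $H-D^\perp\log\rho$. The balls have overlap at most $C_\delta$. Using $W\le1$ and $\int\omega\,dR/R\le J$, the total is at most $C_KJ(\mathcal D(\tau_1)+\theta)$.

(B) For fixed $L$, apply Vitali's covering lemma to the cylinders. An enlarged cylinder contains at most $CL^{m+1}T$ net points. By monotonicity, a given point lies in $U_{R,L}$ for a set of scales of logarithmic measure at most $CL^2$. The total is at most $CK^{-1}\sum_L2^{-L}L^{m+3}\av g$.

(C) For fixed $k$, apply Vitali's lemma to the balls $P(X_i,LR)$. Since
\[
\int2^kR^{-2}1_{\{g\ge2^kR^{-2}\}}\dR\le g,
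\]
the total is at most $CK^{-1}\sum_k(1+k^2)^{-1}\av g$.

(D) For fixed $L$ and $M$, the overlap is $CL^{m+3}$ in spacetime and $\log M$ in scale. For $J$ large, $\omega(R')\ge\omega(R)/2$ whenever $R/M\le R'\le R$. The total is at most $CK^{-1}\sum_{L,M}2^{-L}L^{m+3}(\log M)^{-1/2}\av{\fe+\fn}$. This sum converges because $\log_2M$ is a power of two.
\end{proof}

Lemma \ref{lem:sep} gives no gradient term on the steep parts of a film. The next lemma controls these parts, without any information about the holes in the film.

\begin{lemma}[steep parts of films]\label{lem:steep}
If $\eta$ is small, then $\av\fs\le C\av\fn+CJ$.
\end{lemma}

\begin{proof}
Apply the divergence theorem to $F h\nabla h$, where $F=\sigma b_R\Phi\rho$. There is no boundary term, since $h=0$ on $\partial N$. On the support of $F$ we have $h\le\eta R$ and $|\nabla h|\ge c_1$. Hence
\[
\int\frac{\sigma b_R}{R^2}\Phi\rho\le C\eta\int\Big(\frac{\sigma|\nabla b_R|}R+\frac{\sqrt\sigma\,b_R}R\big(\sqrt g+|D\log\rho|+1\big)\Big)\Phi\rho ,
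\]
with $C$ independent of $\eta$. Integrate against $\omega\,dR/R$.

If $\sigma\nabla b_R\ne0$ and $n_R=0$ at some point, then the second alternative in Definition \ref{def:clean}(3) holds there. So $R$ is comparable to $d$, and $b_{R'}=1$ for $R'\in[d/2,d]$. Thus the first term integrates to at most $C(\fs+\fn)$. For the second term, note that $(\int fR^{-1}\,dR/R)^2\le2\int fR^{-2}\,dR/R$ whenever $0\le f\le1$. We apply this to $f=b_R\omega$, and obtain
\[
\av\fs\le C\eta\,\av{\fs+\fn+g+|D\log\rho|^2+1}.
\]
Now absorb, and use \eqref{eq:G} and $\av{|D\log\rho|^2}\le CJ$.
\end{proof}

\begin{proposition}[main estimate]\label{prop:main}
For every $\eps>0$ there are $\theta_1$, $\theta\le\eps$ and $\tau_1\ge1/\eps$, such that for all large $J$, and all $j$ large depending on $J$,
\[
\sup_{\tau_1+1\le\tau\le2J}\int Q\Phi\rho+\av{\fd+\fe'+\fn}\le\eps J,\qquad\av\fe\le CJ .
\]
The constant $C$ does not depend on $\eps$.
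\end{proposition}

\begin{proof}
The function $Q$ is locally semiconvex and has nonpositive outward derivative. We claim that
\begin{equation}\label{eq:Q}
\heat Q\le-c(\fd+\fe')+C\fn+C(a+r)\fs+CJ .
\end{equation}
The term $-c\fd$ comes from $\partial_t\omega\le0$. By Lemma \ref{lem:sep} we always have $\heat\lambda_R\le CR^{-2}$ and $|\nabla\lambda_R|\le C/R$. This takes care of the scales counted by $\fn$.

Any other scale at which $\lambda_R$ is not locally constant belongs to a block $[d/2,d]$ of scales on which $1-\lambda_R=\chi(d/R)$. Up to a term not involving $d$, this block contributes $-F(\log d)$ to $Q$, where
\[
F'(\log d)=\int\chi'(y)\,\omega(d/y)\,dy,\qquad F''\le aF' .
\]
The heat operator applied to this contribution, with $\omega$ frozen, is at most
\[
-F'\big(\heat\log d-a|\nabla\log d|^2\big).
\]
If the block is counted by $\fe'$, then $\alpha\ge c_1$, and Lemma \ref{lem:sep} bounds this by $-cF'|\nabla\log d|^2+CF'$. Otherwise the block is counted by $\fs$, and the bound is $CF'(a+d)/d^2$ with $d\le r$. Summing over the blocks proves \eqref{eq:Q}.

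Since $|\nabla Q|^2\le J\fe$, we have
\[
\heat(Q\Phi)\le\Phi\heat Q+2a\Phi|\nabla Q||\nabla\ell|\le\Phi\heat Q+C\sqrt a\,(\fe+g)\Phi .
\]
Apply \eqref{eq:mono} to $F=Q\Phi\vartheta$. The derivative of $\vartheta$ contributes at most $C\int_{\tau_1}^{\tau_1+1}\int Q\rho\,d\mu\,d\tau$. By Lemma \ref{lem:generic}(a) and Brakke's regularity theorem \cite{KasaiTonegawa}, almost every point of the limit flow is an interior point of smooth convergence. Near such a point $Q$ is bounded independently of $J$, and elsewhere $Q\le J$. So this contribution is $o(J)$. We obtain
\[
\sup\int Q\Phi\rho\vartheta+\av{\fd+\fe'}\le C\av\fn+C(\sqrt a+e^{-\tau_1})\big(\av{\fe+\fs+g}+J\big)+o(J).
\]
Combine this with \eqref{eq:G}, \eqref{eq:e} and Lemmas \ref{lem:count} and \ref{lem:steep}. Choose first $K$ and $\theta_1$, then $\theta$ and $\tau_1$, then $J$, and finally $j$.
\end{proof}

The count $Q$ does not distinguish the wall from a smooth model. For this purpose we use, for $e^{-2J}\le w\le R_0$,
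\[
Q^0=\int_0^{R_0}\lambda^0_R\,\omega^0\dR,\qquad\omega^0=\frac R{R+w}\cdot\frac{\theta r}{\theta r+R}\le C\omega .
\]

\begin{lemma}[approach to the wall]\label{lem:wall}
In the setting of Proposition \ref{prop:main}, for $\tau_1+1\le\tau'<\tau''\le2J$ we have
\[
\int_{\tau'}^{\tau''}\!\!\int\Big(\int\lambda^0_R|\partial_\tau\omega^0|\dR\Big)\Phi\rho\,d\mu\,d\tau
\le\int Q^0\Phi\rho\,\Big|_{\tau'}+C\eps J+\frac{Ce^{-2\tau'}}w .
\]
If $\Omega$ is mean-convex, the last term can be omitted.
\end{lemma}

\begin{proof}
We repeat the computation above, without $\vartheta$. In a block where $\lambda^0_R$ is not constant, the first alternative of Definition \ref{def:clean}(3) holds. So the necks and the blocks governed by $d$ contribute at most $C(\fn+\fe'+J)$ to $\heat Q^0$. Together with their cross terms they integrate to at most $C\eps J$, by Proposition \ref{prop:main}. Taking the minimum of $d$ and $h$ produces a term with the favourable sign.

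At each point at most one block is governed by $h$. It contributes $-F(h)$, where
\[
F'(h)=\int\chi'(y)\frac{k(h/y)}y\,dy,\qquad k(R)=\frac{\omega^0(R)}R .
\]
From $-k'\ge k/(R+w)\ge k^2$ and Jensen's inequality we get
\[
F'\le\frac1w,\qquad -F''\ge\frac12(F')^2+\frac{cF'}{h+w}.
\]
Now $\heat(-F)=-F'\heat h+F''|\nabla h|^2$. The first part of $F''$ absorbs the cross term with $\Phi$, up to $Ca^2g$. Since $\heat h\ge-C$, what remains is at most $C/w$. Integration in $t$ gives the last term.

If $\Omega$ is mean-convex, then $h$ is superharmonic near the wall. Hence $\heat h\ge D^2h(\nu,\nu)\ge-C|\nabla h|^2$, and this is absorbed by the second part of $F''$.
\end{proof}

\subsection{Proof of the multiplicity-one theorem}

\begin{proposition}[typical scales]\label{prop:typical}
For every $\eps>0$ there is a set $\TT_0\subset\mathbb N$, missing at most $\eps J$ integers of $[0,J]$ for all large $J$, such that each tangent flow at $X_0$ along $\TT_0$ is a smooth model or the wall with multiplicity one.
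\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:main} with some $\eps'\ll\eps$, with $J$ a power of two, and with $j=j(J)$ very large. Write $\av\cdot_\tau$ for the part of $\av\cdot$ coming from $[\tau,\tau+1]$. Let $\TT_0$ consist of the integers $\tau\in(J/2,J]$ for which
\[
\av\fd_\tau\le\frac{C\eps'}\eps,\qquad\av{\fe+\fn}_\tau\le\frac C\eps,\qquad\sup_{T\ge1}\frac1T\sum_{|\tau'-\tau|\le T}\av g_{\tau'}\le\frac C\eps .
\]
Chebyshev's inequality and the maximal inequality give the density statement.

For $\tau\to\infty$ in $\TT_0$, the magnifications of $N^{j(J)}$ by $e^\tau$ form a shrinking blowup sequence. Its limit $V$ is the product of the tangent flow with $\RR$. By \eqref{eq:poly}, $\Phi\ge c$ outside sets of vanishing measure, where $c$ is independent of $\eps$ and $\eps'$. On free faces this holds pointwise, by the Harnack inequality. Hence the collection of all faces satisfies (H1)--(H3).

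If $\eps'/\eps$ is small, the bound on $\fd$ yields an isolated sheet of scale about $\theta$ within a fixed distance of the origin. By Lemma \ref{lem:film}(b), $V$ has a face. By Proposition \ref{prop:faces} this face is a component of $\spt V$, and by (Fr) it is all of $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mult}]
If $x_0\notin\partial\Omega$, or if the density at $X_0$ differs from that of the multiplicity-one wall, then Proposition \ref{prop:typical} gives (ii). So assume that $x_0\in\partial\Omega$ and that all tangent flows have Gaussian mass $1$ before reflection. If they are all supported in the wall, then (i) holds. Otherwise there are $\beta>0$ and integers $\tau_k\to\infty$, along which the tangent flow has Gaussian mass at most $1-\beta$ on the wall.

Let $\eps$ be small. Apply Proposition \ref{prop:main} with $\eps^2$ in place of $\eps$, and Lemma \ref{lem:wall} with
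\[
J=\tau_k/\eps,\qquad\tau'=\tau_k,\qquad\tau''=3\tau_k/2,\qquad w=e^{-\tau''}.
\]
At time $\tau'$ we have $Q^0\le\tau_k/2+C$ everywhere. For each $\xi>0$ we also have $Q^0\le CQ+C_\xi$ on $\{h\ge\xi r\}$, because $\lambda^0_R=\lambda_R$ for $R\le h/20$. So the right side in Lemma \ref{lem:wall} is at most $(1-\beta+C\eps)\tau_k/2$ for large $k$.

Call an integer $\tau$ \emph{wall-like} if $\MM^s$, magnified by $e^\tau$, lies in a sufficiently small neighborhood of the multiplicity-one wall. The neighborhood is chosen, depending only on $\eps$ and $\theta$, so that on $[\tau,\tau+1]$ we have $\lambda^0_R=1$ for all $R\in[\eps\theta r,\theta r/\eps]$, on a set of Gaussian mass at least $1-\eps$. If $w\le\eps^2\theta r$, then the integral of $|\partial_\tau\omega^0|\,dR/R$ over these scales is at least $1-C\eps$. By \eqref{eq:poly}, $\Phi\ge1-C\eps$ off a negligible set. Hence each wall-like $\tau\in[\tau',\tau''-C_\eps]$ contributes at least $1-C\eps$ to the left side. We conclude that for large $k$,
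\begin{equation}\label{eq:prop}
\text{the proportion of wall-like $\tau$ in $[\tau_k,\tfrac32\tau_k]$ is at most }1-\beta+C\eps .
\end{equation}

Let $\TT$ consist of the elements of $\TT_0$ that are not wall-like. All tangent flows along $\TT$ are smooth models. If $\eps\ll\beta$, then $\TT$ is infinite by \eqref{eq:prop}. For every sequence in $\TT$, \eqref{eq:prop} holds with $\beta=1$. So for every large $\tau\in\TT$, the set $\TT$ fills a proportion $1-C\eps$ of $[\tau,\frac32\tau]$. Iterating, we see that $\TT$ has lower density at least $1-C\eps$. This proves (ii).

Finally, suppose that $\Omega$ is mean-convex and $X_0$ is a collision. Apply Lemma \ref{lem:wall} with $w=e^{-2J}$, $\tau''=J$, and a suitable $\tau'\in[\tau_1+1,\tau_1+2]$. As in Proposition \ref{prop:main}, the initial term is $o(J)$. So the right side is at most $C\eps J$. All large $\tau$ are wall-like, so by \eqref{eq:poly} the left side is at least $cJ$. For small $\eps$ this is a contradiction.
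\end{proof}

\section{Generic singularities}\label{sec:generic}

For a smooth self-shrinker $\Sigma$, doubled if necessary, let $\kappa(\Sigma)$ be the supremum of the Dirichlet eigenvalues of
\[
\Delta-\tfrac12x\cdot\nabla+|A|^2+\tfrac12 .
\]
By \cite{CM}, $\kappa\ge\frac12$ always holds, and an embedded shrinker with bounded area ratios and $\kappa\le1$ is a hyperplane or a round cylinder. These are isolated, up to rotation, among varifold shrinkers, by Brakke's theorem and \cite{CIM}. The set of tangent flows at a point is connected. So, as in \cite{BH1}, if one of them is a multiplicity-one cylinder or half-cylinder, then all of them are.

There is a $\gamma>0$, depending on the area ratio bound, such that all other nonflat smooth models satisfy
\begin{equation}\label{eq:gap}
\kappa(\Sigma)\ge1+2\gamma
\end{equation}
(compare \cite{CMS}). Indeed, by (Reg) a sequence with $\kappa\to1$ would subconverge smoothly to a hyperplane or cylinder. The multiplicity is one, since otherwise the difference of two sheets would give $\kappa\le0$ in the limit. This contradicts the isolation.

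Let $E$ be the set of all singular points, on all levels as in Lemma \ref{lem:generic}, which are not cylindrical, half-cylindrical or collisions. At each point of $E$, Theorem \ref{thm:mult}(ii) applies, and the resulting models satisfy \eqref{eq:gap}.

\subsection{Size of the bad set and growth of the Jacobi field}

\begin{lemma}[dimension]\label{lem:dim}
The parabolic Hausdorff dimension of $E$ is at most $n-2$.
\end{lemma}

\begin{proof}
We treat interior and boundary points separately. Fix a large integer $T$, and $\eps\ll1/T$. Let $X\in E$, with associated set $\TT$. We claim that there is a $\delta>0$ such that for all $\tau\in\TT$ with $\tau\ge1/\delta$, the points $X'\in E\cap P(X,2e^{-\tau})$ satisfying
\begin{equation}\label{eq:pinch}
|\Theta(X',R)-\Theta(X)|\le\delta\quad\text{for all }R\le e^{-\tau}/\delta
\end{equation}
lie within distance $e^{-\tau-T}$ of a spatial $(n-2)$-plane. Here each density refers to the level through the point in question.

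We argue as in \cite{CCMSlow}. Let $\delta\to0$ and rescale. The level through $X$ converges to $\sqrt{-t}\,\Sigma$ for a smooth model $\Sigma$, and $X'$ converges to a point $(y,t')$. The levels through $X'$ converge to a flow that is self-similar about $(y,t')$ and has the same density. Since levels are ordered, it lies weakly on one side of $\sqrt{-t}\,\Sigma$. Letting $t\to-\infty$, and using (Fr), (MP) and the equality of densities, we find that this flow is $y+\sqrt{t'-t}\,\Sigma$.

Expanding as $t\to-\infty$ shows that $y\cdot\nu$ does not change sign. This function is an eigenfunction with eigenvalue $\frac12$, so it vanishes by \eqref{eq:gap}. At the next order, $t'H$ does not change sign. It is an eigenfunction with eigenvalue $1$, so $t'=0$. Thus $y$ is a direction of translation invariance of $\Sigma$. These directions span at most $n-2$ dimensions, since the only embedded shrinking curves are the line and the circle. This proves the claim.

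Decompose $E$ into countably many pieces, on each of which $\delta$ is uniform, \eqref{eq:pinch} holds for all pairs of points once $\tau$ is large, and the density bound for $\TT$ holds uniformly. Consider the scales $e^{-kT}$, $k\le k_1$. Sort the points of a piece into at most $2^{k_1}$ classes, according to which of the numbers $kT$ belong to their set $\TT$. Within a class, a ball of radius $e^{-kT}$ is covered by $Ce^{(n-2)T}$ balls of the next radius if $kT\in\TT$ is large. Otherwise it is covered by $Ce^{(n+3)T}$ such balls, and this happens for at most $2T\eps k_1$ values of $k$. So each piece has dimension at most $n-2+C/T+CT\eps$.
\end{proof}

\begin{lemma}[growth]\label{lem:growth}
Let $X_0\in E$. For all sufficiently small $r$, the approximations of the level through $X_0$ satisfy
\[
\liminf_j\iint_{N^j\cap P(X_0,r)}\varphi\ge r^{m+1-\gamma},
\]
where $j$ runs through the full sequence.
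\end{lemma}

\begin{proof}
Let $q$ be as in Section \ref{sec:mult}, and let $\Lambda$ be a large constant. Denote by $\underline\ell(\tau)$ the minimum of $\ell$ on $\{q\le\Lambda r^2\}$ at time $t_0-r^2$, where $r=e^{-\tau}$. By \eqref{eq:g}, $e^{\ell/2}$ is a supersolution of the heat equation. Comparing it with a multiple of $(\Lambda r^2-q-C(t-t_0+r^2))_+$ gives
\begin{equation}\label{eq:noloss}
\underline\ell(\tau')\ge\underline\ell(\tau)-C\qquad\text{for all }\tau'\ge\tau+1 .
\end{equation}

Choose $\TT$ as in Theorem \ref{thm:mult}, with $\eps\ll\gamma$. The models $\Sigma$ arising along $\TT$ form a compact family. By \eqref{eq:gap}, each $\Sigma\times\RR$ has a large connected domain with Dirichlet eigenvalue greater than $1+\frac32\gamma$. The convergence on this domain is smooth. By the Harnack inequality and comparison with the eigenfunction, $\varphi$ grows by at least the factor $ce^{(1+3\gamma)T}$ while $\tau$ increases by $T$. Hence there is an integer $T$ such that
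\[
\underline\ell(\tau+T)\ge\underline\ell(\tau)+(1+2\gamma)T
\]
for all large $\tau\in\TT$ and all $j\ge j(\tau)$.

Starting from a large integer, advance by $T$ at elements of $\TT$, and otherwise by $1$, using \eqref{eq:noloss}. This yields $\underline\ell(\tau)\ge(1+\frac32\gamma)\tau$ for all large $\tau$ and $j\ge j(\tau)$. The part of $N^j$ where $q\le\Lambda(t_0-t)\le cr^2$ lies in $P(X_0,r)$, and by monotonicity it has spacetime area at least $c'r^{m+2}$. The assertion follows.
\end{proof}

\subsection{Proof of the genericity theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have to show that $u(E)$ is a null set. Let $E_k$ be the set of points of $E$ at which Lemma \ref{lem:growth} holds for all $r\le1/k$. Let $P$ be a parabolic ball of radius $r\le1/k$ in $\bar\Omega\times\RR_+$, and let $2P$ be the concentric ball of twice the radius. By Fatou's lemma and \eqref{eq:coarea}, the outer measure of $u(E_k\cap P)$ satisfies
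\[
r^{m+1-\gamma}\,|u(E_k\cap P)|\le\liminf_j\int_\RR\iint_{N^j\cap\{(x,t)\in2P,\,|z|\le r\}}\varphi\,ds\le Cr^{m+3}.
\]
Thus $|u(E_k\cap P)|\le Cr^{2+\gamma}$. Since $n-2\le2$, Lemma \ref{lem:dim} shows that $E_k$ can be covered by balls with $\sum r_i^{2+\gamma}$ arbitrarily small. Hence $|u(E_k)|=0$ for every $k$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:convex}]
The first assertion follows from Theorems \ref{thm:main} and \ref{thm:mult}. If $\Omega$ is not mean-convex, choose $x\in\partial\Omega$ at which the mean curvature vector of the wall points out of $\Omega$. Choose an embedded sphere in $\bar\Omega$ that meets the wall only at $x$ and agrees with it to second order there. Its classical mean curvature flow leaves $\bar\Omega$ immediately. By continuous dependence, every sufficiently nearby hypersurface in $\Omega$ reaches the wall while it is still smooth. Its first point of contact is a collision.
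\end{proof}

\end{document}
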